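\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sq{\mathbb{S}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\D{\mathcal{D}}
\def\HH{\mathcal{H}}
\def\PP{\mathcal{P}}
\def\cc{\mathbf{c}}
\def\eps{\varepsilon}
\def\Ind{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Complex KPZ exponents and the crossover at the $\cc=1$ barrier of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the dyadic tiling of the Gaussian free field introduced by Gwynne, Holden, Pfeffer, and Remy (2020) as a model of Liouville quantum gravity with matter central charge $\cc$. When $\cc>1$, the KPZ exponents $\gamma_\pm$ are complex and the tiling is infinite below a random mesh $\eps_*$. We show that as $\cc\downarrow1$, the variable $\log\eps_*+\pi\sqrt{6/(\cc-1)}$ converges in law to a randomly shifted Gumbel variable. This establishes, for this model, the exponentially large crossover scale predicted by David (1997). Above this mesh, the number of tiles is asymptotic to a constant times $(\gamma_+-\gamma_-)/(\eps^{\gamma_-}-\eps^{\gamma_+})$ times the critical Liouville measure. This gives a probabilistic meaning to the complex exponents and settles the borderline case $\cc=1$. At the crossover, the rescaled number of tiles converges to the total progeny of Neveu's continuous-state branching process.
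\end{abstract}

\section{Introduction and main results}

We study a random tiling of the unit square $\Sq=[0,1]^2$, constructed as follows. Let $h$ be a whole-plane Gaussian free field with average zero on the unit circle, and let $h_r(z)$ be its average on the circle of radius $r$ about $z$. Fix $Q>0$. A dyadic square $S$ with side length $|S|$ and center $v_S$ is given the size
\[
M(S)=|S|^Q\exp\big(h_{|S|/2}(v_S)\big).
\]
Given a mesh $\eps>0$, we start from $\Sq$ and keep cutting a square into four whenever its size exceeds $\eps$. The squares that are reached and not cut are the \emph{tiles}, and $N_\eps$ is their number.

Gwynne, Holden, Pfeffer, and Remy \cite{ghpr} proposed this tiling as a discretization of Liouville quantum gravity with matter central charge $\cc=25-6Q^2$. The relevant Knizhnik--Polyakov--Zamolodchikov (KPZ) exponents are the roots
\[
\gamma_\pm=Q\pm\sqrt{Q^2-4}
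\]
of $\gamma^2-2Q\gamma+4=0$. The KPZ formula of \cite{ghpr} gives $N_\eps=\eps^{-\gamma_-+o(1)}$ when $Q>2$, that is, when $\cc<1$. When $Q<2$, the roots are complex, and almost surely $N_\eps=\infty$ for all small $\eps$. In this paper we describe how the model passes from one behavior to the other. Three questions lead to this problem.
\begin{enumerate}
\item David \cite{david} conjectured that the breakdown of two-dimensional gravity at $\cc=1$, known as the $\cc=1$ barrier, is caused by two renormalization group fixed points which merge and become complex. He predicted that surfaces with $\cc$ slightly above $1$ behave as if $\cc=1$ up to a crossover scale $\exp(\mathrm{const}/\sqrt{\cc-1})$. This mechanism is now called walking \cite{klss,grz}.
\item As pointed out in \cite{ghpr}, the complex values produced by the KPZ formula are hard to interpret probabilistically. In the results of that paper, they signal only that some quantity is infinite.
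\item The KPZ formula of \cite{ghpr} leaves out sets of dimension exactly $Q^2/2$. It therefore does not give the number of tiles at $\cc=1$.
\end{enumerate}

\subsection{Some notation}

Let $\D_k$ be the set of closed dyadic subsquares of $\Sq$ of side $2^{-k}$, and let $\D=\bigcup_k\D_k$. For $S\in\D$, let $N_\eps(S)$ be the number of tiles contained in $S$. We put
\[
\omega=\sqrt{4-Q^2}=\sqrt{(\cc-1)/6},\qquad s(t)=\frac{\sin(\omega t)}{\omega},\qquad
L=\begin{cases}\pi/\omega&\text{if }Q<2,\\ \infty&\text{if }Q\ge2.\end{cases}
\]
Here $s(t)=t$ if $Q=2$. If $Q>2$, then $\omega$ is imaginary, but $s$ is still real. We also define
\begin{equation}\label{psidef}
\psi(t)=e^{-Qt}s(t)=\frac{e^{-\gamma_-t}-e^{-\gamma_+t}}{\gamma_+-\gamma_-}.
\end{equation}
The critical Liouville measure is
\begin{equation}\label{mudef}
\mu(dz)=\lim_{r\to0}\sqrt{\log(1/r)}\;r^2e^{2h_r(z)}\,dz .
\end{equation}
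The same field $h$ is used for every $Q$. We write $X_n\Rightarrow X$ if $(h,X_n)$ converges in law to $(h,X)$. Since the law of $h$ is fixed, this implies that $\E[f(h)g(X_n)]\to\E[f(h)g(X)]$ for bounded measurable $f$ and bounded continuous $g$. The variables $\mathcal E_S$, $S\in\D$, are exponential with mean one and are independent of each other and of $h$. The letters $c$ and $C$ stand for positive constants which may differ between occurrences.

\subsection{The mesh at which the tiling becomes infinite}

Let $\eps_*(S)=\sup\{\eps:N_\eps(S)=\infty\}$ and $\eps_*=\eps_*(\Sq)$. The tiling is infinite when $\log M$ stays above $\log\eps$ along some infinite nested sequence of squares. If the field is replaced by a branching random walk, this is the event of survival above a nearly critical barrier. That problem was analyzed heuristically by Derrida and Simon \cite{ds}. Gantert, Hu, and Shi \cite{ghs} found the logarithmic asymptotics of the survival probability, and Berestycki, Berestycki, and Schweinsberg \cite{bbs11} obtained sharp results for branching Brownian motion. These proofs use the independence of disjoint subtrees, which the free field does not have. For the tiling, \cite{ghpr} gives $\eps_*>0$ when $Q<2$, and we know of no earlier estimate of $\eps_*$ as $Q\uparrow2$.

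\begin{theorem}\label{thm:scale}
There is a constant $\alpha>0$ such that for every $k\ge0$, as $Q\uparrow2$,
\[
\big(e^{2L}\eps_*(S)^2\big)_{S\in\D_k}\Rightarrow\big(\alpha\mu(S)/\mathcal E_S\big)_{S\in\D_k}.
\]
In particular, for all $x\in\R$,
\[
\lim_{\cc\downarrow1}\P\Big(\log\frac1{\eps_*}>\pi\sqrt{\frac6{\cc-1}}+x\Big)=\E\big[\exp(-\alpha e^{2x}\mu(\Sq))\big].
\]
\end{theorem}

Thus $\log(1/\eps_*)$ equals $\pi/|\mathrm{Im}\,\gamma_\pm|$ up to a tight error. The joint statement shows that, in the limit, the tiling first becomes infinite at a location sampled from $\mu$.

\subsection{The number of tiles}

Our next result counts the tiles at all meshes between $1$ and $\eps_*$. One formula holds on both sides of the barrier.

\begin{theorem}\label{thm:count}
There is a constant $\kappa>0$ with the following property. Suppose $Q\to2$, $t\to\infty$, and $L-t\to\infty$, and let $\eps=e^{-t}$. Then for every $S\in\D$,
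\begin{equation}\label{count}
\psi(t)N_\eps(S)=\frac{\eps^{\gamma_-}-\eps^{\gamma_+}}{\gamma_+-\gamma_-}\,N_\eps(S)\longrightarrow\kappa\mu(S)\quad\text{in probability.}
\end{equation}
In particular, if $Q=2$, then $\eps^2\log(1/\eps)N_\eps(S)\to\kappa\mu(S)$ in probability as $\eps\to0$.
\end{theorem}

For $Q<2$, equation \eqref{count} says that $N_\eps$ is close to $\kappa\mu(\Sq)\,\omega\eps^{-Q}/\sin(\omega\log(1/\eps))$. The real part of $\gamma_\pm$ gives the power of $\eps$, and the imaginary part gives the frequency of the sine. This expression has a pole at $t=L$, near which new randomness appears. To describe it, let $(\Xi(v),v\ge0)$ be a continuous-state branching process with Neveu's branching mechanism
\[
\Psi(q)=\frac1{2\kappa}\,q\log\frac q\alpha .
\]
If $\Xi(0)=z$ and $\lambda>0$, then $\E[\exp(-\lambda\int_0^\infty\Xi(v)\,dv)]=e^{-zq}$, where $q>\alpha$ solves $\Psi(q)=\lambda$; see \cite{bingham}.

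\begin{theorem}\label{thm:window}
Fix $x\in\R$ and $S\in\D$, and let $\eps=e^{-L-x}$. Then as $Q\uparrow2$, in the space $[0,\infty]$,
\[
e^{-2L}N_\eps(S)\Rightarrow\int_0^\infty\Xi(v)\,dv,
\]
where, given $h$, the process $\Xi$ is started from $e^{2x}\mu(S)$.
\end{theorem}

\begin{remark}
The crossover therefore takes place when the number of tiles is of order $e^{2L}=\exp(\pi\sqrt{24/(\cc-1)})$. This is exactly the value given by the simplified flow in Section~V of \cite{david}. Moreover, the effective exponent $\gamma(t)=-\psi'(t)/\psi(t)$ in \eqref{count} solves $\gamma'=(\gamma-\gamma_+)(\gamma-\gamma_-)$, which is a flow whose two fixed points merge and become complex at $\cc=1$.
\end{remark}

\begin{remark}
All three theorems concern this tiling in the limit $\cc\to1$, and we do not compute $\alpha$ or $\kappa$. We also do not address the other part of David's scenario, that finite surfaces much larger than the crossover scale are branched polymers. A result of that kind for a related model is proved in \cite{bgp}.
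\end{remark}

\section{Tools, heuristics, and further results}

We derive the three theorems from one limit theorem for a randomly marked tiling. This section states that theorem, outlines its proof, and lists the known results that we use.

\subsection{Marking the squares}

Mark each square of $\D$ with probability $p\in(0,1)$, independently of the other squares and of $h$. Write $X_S=\log M(S)$, and define
\begin{equation}\label{Zdef}
Z_S=\sup\Big\{\min_{S':\,S''\subseteq S'\subseteq S}X_{S'}\;:\;S''\subseteq S\text{ is marked}\Big\}.
\end{equation}
Let $n_\eps(S)$ be the number of dyadic squares $S''\subseteq S$, marked or not, for which the minimum in \eqref{Zdef} exceeds $\log\eps$. These are the squares that are cut if the procedure is started from $S$. Then
\begin{equation}\label{genfun}
\P(Z_S\le\log\eps\,|\,h)=(1-p)^{n_\eps(S)}.
\end{equation}
For $Q$ near $2$, the function $\psi$ decreases strictly to $0$ on $[1,L)$, because $s'/s$ is decreasing and $s'(1)/s(1)<Q$.

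\begin{theorem}\label{thm:master}
There are constants $\alpha,\kappa_0>0$ such that the following holds. Let $\tau=\tau(Q,p)$ be the solution in $(1,L)$ of $\psi(\tau)=\kappa_0p$. Then for every $k\ge0$, as $(Q,p)\to(2,0)$ in any manner,
\[
(Z_S+\tau)_{S\in\D_k}\Rightarrow\Big(\frac12\log\frac{\alpha\mu(S)}{\mathcal E_S}\Big)_{S\in\D_k}.
\]
\end{theorem}

\subsection{A linear equation with two boundary layers}

Let $u(x)=\P(Z_\Sq>x)$, and let $m$ be a fixed quantile of $Z_\Sq$, which will tend to $-\infty$. By the exact scale invariance of the field, $u$ satisfies a linear convolution equation up to two error terms. One comes from the event that several children of $\Sq$ contribute, and it is concentrated near $m$. The other comes from the size and the mark of $\Sq$ itself, and it is concentrated near $0$. The linear equation is solved by $e^{-\gamma_\pm x}$, so between the two layers we expect $e^{Qx}u(x)$ to be a sine wave of frequency $\omega$. The wave starts near $m$ with slope of order $e^{Qm}$, and it should arrive near $0$ at a height of order $p$. This suggests that $\psi(|m|+O(1))$ is of order $p$.

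To obtain convergence, we must determine the phase of the wave in both layers up to $o(1)$. Near $m$, we show that every subsequential limit is a Poisson process directed by $\mu$. Near $0$, we show that the limit depends linearly on two parameters. An exact identity then links the two layers.

Several of these ingredients have earlier forms. Weights of the form $e^{Qx}\sin(\omega x)$ are standard for branching Brownian motion with absorption \cite{kesten,bbs13}. In \cite{bbs13,ms} they are matched with a two-term expansion of the law of the derivative martingale, which produces Neveu's process and, in \cite{bbs11,ms}, the constant in the survival probability. Treating a distributional equation as a linear equation with an error term is the method of Durrett and Liggett \cite{dl} and Goldie \cite{goldie}, and it was applied to exactly scale invariant critical chaos in \cite{bknsw}. Exact linear identities for Fisher--KPP fronts appear in \cite{bbd}. Our identification of $\mu$ is related to the characterization of Biskup and Louidor \cite{bl}.

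\subsection{Gaussian inequalities and the critical measure}\label{sec:tools}

We use the following known facts.
\begin{enumerate}
\item[(T1)] Increasing events of a Gaussian vector with nonnegative covariances are positively correlated \cite{pitt}.
\item[(T2)] Suppose all correlations between two jointly Gaussian linear spaces are at most $1/3$. If $f$ is a function of the first and $g$ of the second, then $\E[fg]\le\|f\|_{4/3}\|g\|_{4/3}$. This is hypercontractivity \cite{nelson}.
\item[(T3)] If $(X,Y)$ is a Gaussian vector and $f,g$ are smooth with bounded gradients, then the Gaussian covariance identity \cite{hps} gives
\[
|\Cov(f(X),g(Y))|\le\max_{i,j}|\Cov(X_i,Y_j)|\cdot\sup\|\nabla f\|_{\ell^1}\cdot\E\|\nabla g(Y)\|_{\ell^1}.
\]
\item[(T4)] Let $\sigma^2=\log2$, let $\varphi$ be the $N(0,\sigma^2)$ density, and let $(\eta_j)$ be a random walk from $0$ with step density $\varphi$. For $y\ge0$ and $k\ge1$, the ballot estimate \cite{kozlov} and optional stopping give
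\[
\P\big(\max_{j\le k}\eta_j<y\big)\le\frac{C(1+y)}{\sqrt k},\qquad
\E\big[y-\eta_k;\,\max_{j\le k}\eta_j<y\big]\le C(1+y).
\]
\item[(T5)] The limit \eqref{mudef} exists in probability for the vague topology. Almost surely $\mu$ is locally finite, has no atoms, and charges every nonempty open set \cite{drsv1,drsv2,js,powell}.
\end{enumerate}
A fixed line almost surely has $\mu$-measure zero. Indeed, the probability that it is charged is unchanged by translations, and only countably many parallel lines can be charged.

\subsection{Organization of the paper}

Section \ref{sec:main} deduces Theorems \ref{thm:scale}, \ref{thm:count}, and \ref{thm:window} from Theorem \ref{thm:master}. Section \ref{sec:apriori} derives the equation for $u$ and localizes its error terms. The two layers are studied in Sections \ref{sec:front} and \ref{sec:origin}, and they are matched in Section \ref{sec:match}.

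\section{The number of tiles and the crossover scale}\label{sec:main}

We first record how $\psi$ behaves. We have
\begin{equation}\label{addition}
s(t+y)=s(t)s'(y)+s'(t)s(y),\qquad|s'|\le1+|\omega||s|,
\end{equation}
and $s(y)\to y$ and $s'(y)\to1$ as $Q\to2$.

\begin{lemma}\label{lem:psi}
Let $Q\to2$ and $t\to\infty$, and fix $y\in\R$.
\begin{enumerate}
\item If $L-t\to\infty$, then $s(t)\to\infty$ and $\psi(t+y)/\psi(t)\to e^{-2y}$.
\item If $L-t\to y_0\in\R$, then $e^{Qt}\psi(t+y)\to e^{-2y}(y_0-y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from \eqref{addition} and $s(t)\ge\frac2\pi\min(t,L-t)$. The second follows from $s(t+y)=s(L-t-y)$.
\end{proof}

Almost surely, $M$ tends to zero along the dyadic squares containing Lebesgue-almost every point. Hence every square that is cut contains a smaller tile. It follows that
\begin{equation}\label{Nn}
N_\eps(S)=3n_\eps(S)+1\qquad\text{whenever }\eps<\min_{S'\supsetneq S}M(S'),
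\end{equation}
also when $n_\eps(S)=\infty$. For fixed $S$, the condition in \eqref{Nn} holds with probability tending to one as $\eps\to0$ and $Q\to2$. We take $\alpha$ from Theorem \ref{thm:master} and put $\kappa=3\alpha\kappa_0$.

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Fix $Q<2$ and let $p\to0$. Then $\tau\to L$, and by \eqref{genfun}, $e^{Z_S}$ converges in probability to $\tilde\eps(S)=\sup\{\eps:n_\eps(S)=\infty\}$. We can therefore choose $p=p(Q)\to0$ so small that, as $Q\uparrow2$,
\[
e^{2(Z_S+\tau)}-e^{2L}\tilde\eps(S)^2\to0\quad\text{in probability for all }S\in\D_k.
\]
Theorem \ref{thm:master} now gives the result with $\tilde\eps(S)$ in place of $\eps_*(S)$. In particular $\tilde\eps(S)\to0$ in probability. By \eqref{Nn}, we then have $\eps_*(S)=\tilde\eps(S)$ with probability tending to one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $T=\psi(t)n_\eps(S)/\kappa_0$. Given $\lambda>0$, define $p$ by $1-p=e^{-\lambda\psi(t)/\kappa_0}$. Then $p\to0$ and $\kappa_0p\sim\lambda\psi(t)$, so $t-\tau\to\frac12\log\lambda$ by Lemma \ref{lem:psi}. For bounded measurable $f$, equation \eqref{genfun} and Theorem \ref{thm:master} give
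\[
\E[f(h)e^{-\lambda T}]=\E[f(h);\,Z_S+\tau\le\tau-t]\to\E[f(h)e^{-\lambda\alpha\mu(S)}].
\]
Taking $\lambda=2$ and $f=1$, and then $\lambda=1$ and $f=e^{-\alpha\mu(S)}$, we get $\E[(e^{-T}-e^{-\alpha\mu(S)})^2]\to0$. Thus $T\to\alpha\mu(S)$ in probability, and \eqref{Nn} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:window}]
Given $\lambda>0$, define $p$ by $1-p=\exp(-3\lambda e^{-2L})$. Since $(2-Q)L\to0$, Lemma \ref{lem:psi} gives $e^{2L}\psi(L-y)\to ye^{2y}$. Hence $L-\tau$ converges to the positive solution $y$ of $ye^{2y}=3\kappa_0\lambda$. The number $q=\alpha e^{2y}$ satisfies $\Psi(q)=\lambda$. By \eqref{genfun} and Theorem \ref{thm:master},
\[
\E\big[f(h)\exp(-3\lambda e^{-2L}n_\eps(S))\big]=\E[f(h);\,Z_S+\tau\le\tau-L-x]\to\E\big[f(h)\exp(-qe^{2x}\mu(S))\big].
\]
This holds for all $\lambda>0$ and all bounded measurable $f$, so the result follows from \eqref{Nn}.
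\end{proof}

\section{A priori estimates}\label{sec:apriori}

Adding a function $b(h)$, constant in space, to the field adds $b$ to every $Z_S$ and multiplies $\mu$ by $e^{2b}$. Theorem \ref{thm:master} therefore does not depend on how $h$ is normalized, and from now on we assume that $h_2(v_\Sq)=0$. We take $(Q,p)$ close enough to $(2,0)$, and constants do not depend on $(Q,p)$. Unspecified limits are taken as $(Q,p)\to(2,0)$.

\subsection{Decomposition of the field}

For signed measures of total mass zero, compact support, and finite energy, we have
\[
\Cov\big((h,\rho),(h,\rho')\big)=-\iint\log|z-w|\,\rho(dz)\rho'(dw).
\]
Let $D_S$ be the closed disc of radius $2|S|$ about $v_S$, and note that $D_{S'}\subseteq D_S$ when $S'\subseteq S$. Let $\HH_S$ be the closed linear span of the variables $(h,\rho)$ for such measures $\rho$ supported in $D_S$. Let $\HH_S^\perp$ be its orthogonal complement in the Gaussian space of $h$. Put
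\[
V_S=h_{2|S|}(v_S)+Q\log|S|,\qquad\Delta_S=X_S-V_S\in\HH_S .
\]
The ancestors of $S\in\D_k$ are denoted by $\Sq=S_0\supset\dots\supset S_k=S$. We call $S,S'\in\D_k$ \emph{separated} if $|v_S-v_{S'}|\ge8\cdot2^{-k}$.

\begin{lemma}\label{lem:field}
Let $S\in\D_k$.
\begin{enumerate}
\item The sequence $(V_{S_j})_{j\le k}$ is a random walk from $0$ with $N(-Q\sigma^2,\sigma^2)$ steps, and it is independent of $\HH_S$. Also $\Var\Delta_S=2\sigma^2$.
\item For all $S'\in\D$, we have $\Cov(X_S,X_{S'})\ge0$, and both $\Cov(\Delta_S,X_{S'})$ and $\Cov(\Delta_S,V_{S'})$ lie in $[0,2\sigma^2]$.
\item If $j\le k$ and $S'\subseteq S$, then $|\Cov(X_{S_j},X_{S'}-V_S)|\le2^{j-k+3}$.
\item If $S$ and $S'$ are separated, then all correlations between $\HH_S$ and $\HH_{S'}$ are at most $1/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The uniform law on the circle of radius $r$ about $v$ has potential $-\log\max(|z-v|,r)$, which is constant inside the circle. This gives part 1. It also shows that the covariance kernel of $h$ on $D_\Sq$ is $\log(2/|z-w|)$, which is positive on $\Sq$. The potential associated with $\Delta_S$ takes values in $[0,\log4]$, vanishes off the interior of $D_S$, and is $2/|S|$-Lipschitz. This gives the rest of part 2. It gives part 3 as well, since by part 1 we may replace $X_{S_j}$ by $\Delta_{S_j}$, and $D_S$ has diameter $2^{2-k}$.

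For part 4, expand $h$ in Fourier series on the circles of radius $e^t$ about $v_S$. The modes are independent processes in $t$. Mode zero is a Brownian motion, of which only the increments are involved, and mode $n\ge1$ is a stationary Ornstein--Uhlenbeck process with correlation $e^{-n|t-t'|}$. The space $\HH_S$ involves only radii at most $2|S|$, while $\HH_{S'}$ involves only radii at least $6|S|$.
\end{proof}

By part 1, for $S\in\D_k$ and $f\ge0$,
\begin{equation}\label{tilt}
4^k\,\E\big[e^{QV_S}f(V_{S_0},\dots,V_{S_k})\big]=e^{k\omega^2\sigma^2/2}\,\E f(\eta_0,\dots,\eta_k).
\end{equation}
The variable $Z_S-V_S$ is a function of $\HH_S$ and of the marks in $S$. Since $h$ is invariant under translations and dilations modulo constants, $Z_S-V_S$ has the law of $Z_\Sq$. Given the marks, $Z_S$ is an increasing function of $(X_{S'})_{S'\subseteq S}$ which is $1$-Lipschitz for the supremum norm. It is the increasing limit of the variables obtained by ignoring the marks beyond a finite level, so (T1) applies to it. Finally, suppose $\Gamma$ is a centered element of the Gaussian space with $\Cov(\Gamma,X_{S'})\le b$ for all $S'\subseteq S$. Then the Cameron--Martin formula gives
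\begin{equation}\label{CM}
\E[e^\Gamma;\,Z_S>x]\le e^{\Var(\Gamma)/2}\,\P(Z_S>x-b).
\end{equation}

\subsection{The equation for the tail}

Let $u(x)=\P(Z_\Sq>x)$ and $Z^*=\max_{S\in\D_1}Z_S$. Let $\PP f(x)=4\E f(x-\xi)$, where $\xi$ is $N(-Q\sigma^2,\sigma^2)$, so that
\[
\PP^ku(x)=\sum_{S\in\D_k}\P(Z_S>x).
\]
We have $Z_\Sq=X_\Sq$ if $\Sq$ is marked, and $Z_\Sq=\min(X_\Sq,Z^*)$ otherwise. Therefore $u=\PP u-F-K+pG$, where
\begin{gather*}
F(x)=\E\big[(\#\{S\in\D_1:Z_S>x\}-1)^+\big],\\
K(x)=\P(X_\Sq\le x<Z^*),\qquad G(x)=\P(Z^*\le x<X_\Sq).
\end{gather*}
Put $U=e^{Qx}u$, $A=e^{Qx}F$, and $B=e^{Qx}(K-pG)$. By \eqref{tilt},
\begin{equation}\label{Pk}
e^{Qx}\PP^ku(x)=e^{k\omega^2\sigma^2/2}\,\E U(x+\eta_k),
\end{equation}
and the equation becomes
\begin{equation}\label{maineq}
e^{\omega^2\sigma^2/2}\,\varphi*U-U=A+B.
\end{equation}

\begin{lemma}\label{lem:reg}
The following hold.
\begin{enumerate}
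\item We have $p\le2u(0)$. If $x\le0$, then $\P(Z^*>x)\le2u(x)$ and $K(x)\le2\P(X_\Sq\le x)u(x)$.
\item If $x\le0\le y$, then $u(x-y)\le Ce^{Cy}u(x)$.
\item For every sufficiently large $\lambda$, we have $u(x)+\PP u(x)\le C_\lambda e^{-\lambda x}u(0)$ for all $x\in\R$.
\item The function $u$ is smooth and strictly decreasing, and $|u'(x)|\le Cu(x-1)$.
\item For every fixed $x$, we have $u(x)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X_\Sq$ is centered, $u(0)\ge p/2$. By (T1), $u(x)\ge\P(X_\Sq>x)\P(Z^*>x)$ and $K(x)\le\P(X_\Sq\le x)\P(Z^*>x)$. This proves part 1. For $x\le0$ it gives $u(x)\ge\frac12\P(\xi\ge1)u(x-1)$, and part 2 follows by iteration.

For $x\ge0$, we use $Z_\Sq\le X_\Sq=\Delta_\Sq$, then \eqref{CM}, then part 2 to get
\[
u(x)\le e^{-\lambda x}\E[e^{\lambda\Delta_\Sq};\,Z_\Sq>0]\le C_\lambda e^{-\lambda x}u(-2\sigma^2\lambda)\le C_\lambda e^{-\lambda x}u(0).
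\]
For $x<0$ and large $\lambda$, the same bound follows from part 2. Applying $\PP$ to it completes part 3.

The variable $h_1(v_\Sq)$ has density $\varphi$ and is independent of $Z_\Sq-h_1(v_\Sq)$, because $\Sq$ lies inside the circle of radius $1$ about $v_\Sq$. Hence $u$ is the convolution of $\varphi$ with a tail function. Part 4 follows because $|\varphi'(y)|\le C(\varphi(y-1)+\varphi(y+1))$.

Finally, $u(x)\le4^kp+4^k\P(X_S>x)$ for $S\in\D_k$, and $X_S$ is $N(-Qk\sigma^2,(k+2)\sigma^2)$. The last term is continuous in $Q$ and is $O(k^{-1/2})$ at $Q=2$. This gives part 5.
\end{proof}

\begin{lemma}\label{lem:pair}
There is $\delta\in(0,1)$ such that for separated $S,S'\in\D_k$ and $x\le0$,
\[
\P(Z_S>x,\,Z_{S'}>x)\le C^ku(x)^{1+\delta}.
\]
\end{lemma}

\begin{proof}
The marks in $S$ and $S'$ are independent. Applying (T2) to the conditional probabilities given $h$, we find that $Z_S-V_S$ and $Z_{S'}-V_{S'}$ both exceed $y$ with probability at most $u(y)^{3/2}$. Hence for $t\ge0$, by part 2 of Lemma \ref{lem:reg},
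\begin{align*}
\P(Z_S>x,\,Z_{S'}>x)&\le u(x-t)^{3/2}+2\E[u(x-V_S);\,V_S>t]\\
&\le Ce^{Ct}u(x)^{3/2}+C^ke^{-t}u(x).
\end{align*}
Take $t=\delta\log(1/u(x))$ with $\delta$ small.
\end{proof}

For $k\ge3$, the set $\D_k$ contains $4^k/64$ pairwise separated squares. Choose $b_k\ge0$ so that, with probability at least $1/2$, all squares of level less than $k$ satisfy $X_S>-b_k$. On this event, if $x\le-b_k$ and $S\in\D_k$, then $Z_S>x$ implies $Z_\Sq>x$. By (T1), Bonferroni's inequality, and Lemma \ref{lem:pair}, there is a constant $C_1$ such that $u(x)\ge\PP^ku(x)/128-C_1^ku(x)^{1+\delta}$ for $x\le-b_k$. Thus
\begin{equation}\label{256}
\PP^ku(x)\le256\,u(x)\qquad\text{if }x\le-b_k\text{ and }C_1^ku(x)^\delta\le1.
\end{equation}
Fix $u_*\in(0,1)$ with $C_1^5u_*^\delta\le1$, and define $m=m(Q,p)$ by
\[
u(m)=u_*.
\]
By Lemma \ref{lem:reg}, we have $m\to-\infty$.

\subsection{Localization of the error terms}

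\begin{lemma}\label{lem:slow}
We have $u(x)\le Ce^{-c(x-m)}$ for $x\in[m,0]$. Moreover, for every $\theta>0$ there is $C_\theta$ such that, for $(Q,p)$ close enough to $(2,0)$,
\begin{equation}\label{slow}
U(y)\le C_\theta e^{\theta|x-y|}U(x)\qquad\text{for all }x\in[m,0],\ y\in\R.
\end{equation}
In particular, $u(0)=e^{Qm+o(|m|)}$.
\end{lemma}

\begin{proof}
By the symmetry of the Gaussian law, $\PP^5u(x)\ge512\,u(x+5Q\sigma^2)$. Hence \eqref{256} gives $u(x+5Q\sigma^2)\le u(x)/2$ on $[m,-b_5]$, which proves the first claim.

By the first claim, for each $k\ge3$ there is $b_k'$ such that \eqref{256} applies throughout $I=[m+b_k',-b_k']$. If $k|\omega|^2\le1$, then \eqref{Pk} gives $\E U(x+\eta_k)\le CU(x)$ for $x\in I$. Suppose $|y-x|\le\sqrt k$. We have $U\ge e^{-Q}U(y)$ on $[y-1,y]$, and $x+\eta_k$ falls in this interval with probability at least $c/\sqrt k$. Therefore $U(y)\le C\sqrt k\,U(x)$, with $C$ independent of $k$. Choose $k$ such that $C\sqrt k\le e^{\theta\sqrt k}$. Iterating, we get \eqref{slow} for $x,y\in I$.

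On $(-\infty,0]$, the function $U$ changes by a bounded factor over a bounded distance, by part 2 of Lemma \ref{lem:reg}. So \eqref{slow} extends to $x,y\in[m,0]$. Finally, $U(y)\le U(m)/u_*$ for $y\le m$, and $U(y)\le CU(0)$ for $y\ge0$ by part 3 of Lemma \ref{lem:reg}.
\end{proof}

\begin{lemma}\label{lem:AB}
For all $x\in\R$, we have $0\le A(x)\le Ce^{Qm}e^{-c|x-m|}$ and $|B(x)|\le Cu(0)e^{-|x|}$.
\end{lemma}

\begin{proof}
The bound on $B$ follows from parts 1--3 of Lemma \ref{lem:reg}, together with $K\le\PP u$ and $G(x)\le\P(X_\Sq>x)$. For $x\le m$, the bound on $A$ follows from $F\le3$.

Let $x\in[m,0]$. The quantity $F(x)$ is at most the sum, over pairs of distinct $R,R'\in\D_1$, of $\P(Z_R>x,\,Z_{R'}>x)$. Fix $k\ge1$. If $Z_R>x$, then $R$ contains either a marked square of level less than $k$ or a square $S\in\D_k$ with $Z_S>x$, and the same is true of $R'$. The marks in $R$ are independent of $Z_{R'}$, so by part 1 of Lemma \ref{lem:reg} the first alternative contributes at most $C4^ku(x)^2$. Separated pairs $S\subseteq R$, $S'\subseteq R'$ contribute at most $C^ku(x)^{1+\delta}$. At most $C2^k$ squares $S\subseteq R$ belong to a pair that is not separated, so these pairs contribute at most $C2^{-k}\PP^ku(x)$. By \eqref{Pk} and \eqref{slow} with $\theta=1/2$, we have $\PP^ku(x)\le C2^{k/2}u(x)$. Therefore
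\[
F(x)\le C^ku(x)^{1+\delta}+C2^{-k/2}u(x).
\]
Taking $k=\lceil c\log(1/u(x))\rceil$ with $c$ small gives $F(x)\le Cu(x)^{1+\delta'}$ for some $\delta'>0$. Thus $A(x)\le CU(x)u(x)^{\delta'}$, and the required bound follows from Lemma \ref{lem:slow} with $\theta$ small.

For $x\ge0$, we have $F(x)\le\min(F(0),\PP u(x))$. Taking the geometric mean and using part 3 of Lemma \ref{lem:reg} gives $A(x)\le Cu(0)^{1+\delta'/2}e^{-x}$. By Lemma \ref{lem:slow}, $u(0)^{1+\delta'/2}\le Ce^{Qm}e^{-c|m|}$, which completes the proof.
\end{proof}

The next lemma will ensure that $|m|$ lies on the first arch of the sine.

\begin{lemma}\label{lem:arch}
For $(Q,p)$ close enough to $(2,0)$, we have $|m|\le3L/2$.
\end{lemma}

\begin{proof}
Suppose $|m|>3L/2$, so that $Q<2$. The interval $I=[0.9m,0.1m]$ has length at least $1.2L$. By Lemmas \ref{lem:slow} and \ref{lem:AB}, $|A+B|\le Ce^{-c|m|}U$ on $I$, and $e^{-c|m|}=o(\omega^2)$. Hence \eqref{maineq} gives $\varphi*U\le e^{-0.45\omega^2\sigma^2}U$ on $I$. Since $U$ is continuous and positive, iteration shows that the walk started at the midpoint of $I$ stays in $I$ for $k$ steps with probability $O(e^{-0.45k\omega^2\sigma^2})$ as $k\to\infty$. On the other hand, Brownian motion stays in $I$ up to time $k\sigma^2$ with probability at least $ce^{-k\sigma^2\pi^2/(2|I|^2)}\ge ce^{-0.35k\omega^2\sigma^2}$. This is a contradiction.
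\end{proof}

Both layers will be analyzed with the following renewal estimate.

\begin{lemma}\label{lem:linear}
Suppose $0\le f(x)\le C(1+e^{Cx})$, that $f(x)\to0$ as $x\to-\infty$, and that $j=\varphi*f-f$ satisfies $|j(x)|\le Ce^{-c|x|}$. Then for some $c'>0$, as $x\to\infty$,
\[
f(x)=\frac2{\sigma^2}\int_\R(x-y)j(y)\,dy+O(e^{-c'x}).
\]
If $j=0$, then $f=0$.
\end{lemma}

\begin{proof}
Let $g=\frac12\int_0^{\sigma^2}\varphi_t\,dt$, where $\varphi_t$ is the $N(0,t)$ density. Then $g''=\varphi-\delta_0$, so $w=g*f$ satisfies $w''=j$. Since $w$ vanishes at $-\infty$, we get $w(x)=\int_{-\infty}^x(x-y)j(y)\,dy$. The ratio of the Fourier transforms of $\varphi$ and $g$ is $z^2/(e^{\sigma^2z^2/2}-1)$, which is even, analytic, and rapidly decaying in the strip $|\mathrm{Im}\,z|\le1$. Hence $\varphi=\tilde g*g$ for an even function $\tilde g$ with $|\tilde g(x)|\le Ce^{-|x|}$ and $\int\tilde g=2/\sigma^2$. Both claims follow from $f=\tilde g*w-j$.
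\end{proof}

\section{The layer near $m$: convergence to the critical measure}\label{sec:front}

Define $\alpha_0>0$ by $\E[e^{-\alpha_0\mu(\Sq)}]=1-u_*$. The purpose of this section is to prove the following result.

\begin{proposition}\label{prop:front}
For every $k$, we have
\[
(Z_S-m)_{S\in\D_k}\Rightarrow\Big(\frac12\log\frac{\alpha_0\mu(S)}{\mathcal E_S}\Big)_{S\in\D_k}.
\]
Moreover, $e^{-Qm}A(m+\cdot)$ converges pointwise to a function $\bar A$ with $\int\bar A>0$.
\end{proposition}

\subsection{Subsequential limits}

By compactness and part 4 of Lemma \ref{lem:reg}, every sequence $(Q,p)\to(2,0)$ has a subsequence along which $u(m+\cdot)\to\bar u$ locally uniformly and $(Z_S-m)_{S\in\D}\Rightarrow(\zeta_S)_{S\in\D}$ in $[-\infty,\infty]^\D$. Fix such a subsequence. Then $\P(\zeta_\Sq>x)=\bar u(x)$ and $\bar u(0)=u_*$.

Let $\bar U=e^{2x}\bar u$. Lemmas \ref{lem:slow} and \ref{lem:AB} give $e^{-Qm}B(m+x)\to0$. Hence, by \eqref{maineq},
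\begin{equation}\label{Abar}
e^{-Qm}A(m+\cdot)\to\bar A:=\varphi*\bar U-\bar U,\qquad0\le\bar A(x)\le Ce^{-c|x|}.
\end{equation}
The function $\bar A$ is continuous and $\bar U\ne0$. Lemma \ref{lem:linear} therefore shows that $\int\bar A>0$ and
\begin{equation}\label{tail}
\bar u(x)\le C(1+|x|)e^{-2x}.
\end{equation}
The variable $Z_S$ equals the maximum of $Z_{S'}$ over the children $S'$ of $S$, unless $S$ is marked or this maximum exceeds $X_S$. Both exceptions have vanishing probability, by part 5 of Lemma \ref{lem:reg}. Hence $\zeta_S$ is the maximum of $\zeta_{S'}$ over the children of $S$.

In the rest of this section, $V_S$ is defined with $Q=2$. A \emph{ray} is a nested sequence $(S_j)_{j\ge0}$ with $S_j\in\D_j$, and we identify a square with the set of rays through it. For $v\in\R$, let $\mathcal N_v$ be the counting measure of the set of rays with $v+\zeta_{S_j}>0$ for all $j$. By the maximum property, $\mathcal N_v(S)\ge1$ if and only if $\zeta_S>-v$, and
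\begin{equation}\label{Nlimit}
\#\{S'\in\D_k:S'\subseteq S,\ \zeta_{S'}>-v\}\uparrow\mathcal N_v(S)\qquad\text{as }k\to\infty.
\end{equation}

\subsection{A characterization of the critical measure}

Consider a jointly measurable family $(\nu_v)_{v\in\R}$ of random measures on rays, defined on the same probability space as $h$. We call it \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] For each $S$, the restriction of $\nu_v$ to $S$ is $\nu^S_{v+V_S}$, where $(\nu^S,(V_{S'}-V_S)_{S'\subseteq S})$ is independent of $\HH_S^\perp$ and, after rescaling $S$ to $\Sq$, has the law of $(\nu,(V_{S'})_{S'\in\D})$.
\item[(A2)] We have $\E[1\wedge\nu_v(\Sq)]\le C(1+|v|)e^{2v}$.
\item[(A3)] Each $\nu_v$ is the counting measure of a set, or is finite and has no atoms.
\end{enumerate}
Since $\mu$ does not charge the dyadic lines, we may regard its restriction to $\Sq$ as a measure on rays.

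\begin{lemma}\label{lem:adm}
The families $(\mathcal N_v)$ and $(e^{2v}\mu)$ are admissible.
\end{lemma}

\begin{proof}
The family $(Z_{S'}-V_S-m)_{S'\subseteq S}$ is a function of $\HH_S$ and the marks in $S$, and is a copy of $(Z_{S'}-m)_{S'\in\D}$. The resulting independence and equality in law pass to the limit, which gives (A1) for $\mathcal N$. Property (A2) is \eqref{tail}, and (A3) holds by definition.

For $\mu$, property (A1) follows by a change of variables in \eqref{mudef}, and (A3) is part of (T5). Let $V^*=\sup_SV_S$ and $y>0$. Summing over the squares at which a ray first reaches level $y$ and using \eqref{tilt}, we get
\begin{equation}\label{Vstar}
\P(V^*\ge y)\le e^{-2y}.
\end{equation}
For $z\in S\in\D_k$, the variable $h_{|S|}(z)-h_{2|S|}(v_S)$ lies in $\HH_S$ and has variance $\sigma^2$. We apply Fatou's lemma to \eqref{mudef} with $r=2^{-k}$, and then \eqref{tilt} and (T4), to obtain
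\[
\E[\mu(\Sq);\,V^*<y]\le C\limsup_{k\to\infty}\sqrt k\sum_{S\in\D_k}\E\big[e^{2V_S};\,\max_{j\le k}V_{S_j}<y\big]\le C(1+y).
\]
Together with \eqref{Vstar} for $y=|v|$, this gives (A2) for $v<0$. For $v\ge0$ it is trivial.
\end{proof}

\begin{lemma}\label{lem:unique}
If $(\nu_v)$ is admissible, then there is a constant $\alpha'\ge0$ such that $\E[\nu_v(R)\,|\,h]=\alpha'e^{2v}\mu(R)$ for all $v\in\R$ and $R\in\D$.
\end{lemma}

\begin{proof}
Fix $\beta>0$. Let $\nu_v^\beta$ be the restriction of $\nu_v$ to the rays with $v+V_{S_j}<\beta$ for all $j\ge0$, and let $H(v)=\E\nu_v^\beta(\Sq)$. For $S\in\D_k$, let $\mathcal B_S$ be the event that $v+V_{S_j}<\beta$ for all $j\le k$. By (A3),
\[
\nu_v^\beta(\Sq)\le\liminf_{k\to\infty}\sum_{S\in\D_k}\Ind_{\mathcal B_S}\,(1\wedge\nu_v(S)).
\]
Fatou's lemma, (A1), (A2), \eqref{tilt}, and (T4) now give $H(v)\le C_\beta(1+\beta-v)e^{2v}$ for $v<\beta$. By (A1) and \eqref{tilt}, the function $f(y)=e^{2(y-\beta)}H(\beta-y)$ satisfies $f=\Ind_{(0,\infty)}\cdot(\varphi*f)$. Thus $\varphi*f-f$ vanishes on $(0,\infty)$ and has Gaussian decay at $-\infty$. By Lemma \ref{lem:linear}, there is $a(\nu)\ge0$, possibly depending on $\beta$, such that
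\begin{equation}\label{Hasymp}
H(v)=e^{2v}\big(a(\nu)(\beta-v)+O(1)\big)\qquad\text{uniformly in }v<\beta.
\end{equation}

Let $\Gamma=(h,\rho)$, where $\rho$ is a smooth compactly supported function with integral zero, and let $\Gamma_S$ be the orthogonal projection of $\Gamma$ on $\HH_S$. The potential of $\rho$ is Lipschitz. Subtracting its value at $v_S$ and multiplying by a cutoff, we see that on $D_S$ it agrees, up to a constant, with a function of Dirichlet norm $O(|S|)$. Hence $\Var\Gamma_S=O(|S|^2)$, and $\max_{S\in\D_k}|\Gamma_S|\to0$ almost surely. Since $\nu^\beta_v(\Sq)$ is integrable and $\Gamma-\Gamma_S\in\HH_S^\perp$, we get
\[
\E[e^{i\Gamma}\nu_v^\beta(R)]=\lim_{k\to\infty}\sum_S\E\big[e^{i(\Gamma-\Gamma_S)}\nu_v^\beta(S)\big]
=\lim_{k\to\infty}\sum_S\E\big[e^{i(\Gamma-\Gamma_S)}\Ind_{\mathcal B_S}H(v+V_S)\big],
\]
where the sums are over $S\in\D_k$ with $S\subseteq R$. By \eqref{tilt} and (T4), the error term in \eqref{Hasymp} contributes $O(k^{-1/2})$. Therefore
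\begin{equation}\label{universal}
\E[e^{i\Gamma}\nu_v^\beta(R)]=\lim_{k\to\infty}a(\nu)\sum_S\E\big[e^{i(\Gamma-\Gamma_S)}\Ind_{\mathcal B_S}(\beta-v-V_S)e^{2(v+V_S)}\big].
\end{equation}
The sum on the right does not depend on $\nu$.

Formula \eqref{universal} also holds for the family $(e^{2v}\mu)$, with a constant $a(\mu)$. Taking $\Gamma=0$ and $v=0$, and using \eqref{Vstar} and $\mu(R)>0$, we see that $a(\mu)>0$. Let $\alpha'=a(\nu)/a(\mu)$. The variables $\Gamma$ form a linear space which generates $\sigma(h)$, so \eqref{universal} determines conditional expectations given $h$. On the event $\{v+V^*<\beta\}$ the restriction has no effect, and thus $\E[\nu_v(R)\,|\,h]=\alpha'e^{2v}\mu(R)$ on this event. These events increase with $\beta$ and have positive probability when $v=0$, so $\alpha'$ does not depend on $\beta$. Letting $\beta\to\infty$ finishes the proof.
\end{proof}

\subsection{Conditional independence}

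\begin{lemma}\label{lem:indep}
For every $k$, the variables $\zeta_S$, $S\in\D_k$, are conditionally independent given $h$.
\end{lemma}

\begin{proof}
First let $R_1,\dots,R_n$ be disjoint finite unions of closed dyadic squares. Write $Z_{R_i}$ and $\zeta_{R_i}$ for the maxima over the squares making up $R_i$. Choose open sets with $R_i\subset O_i$ and $\overline{O_i}\subset O_i'$, where the $O_i'$ are disjoint and lie in the interior of $D_\Sq$. By the Markov property of the free field, the restriction of $h$ to $\bigcup O_i'$ is a sum of independent zero-boundary fields on the $O_i'$ and an independent harmonic function. After multiplying the harmonic function by a cutoff, the Cameron--Martin theorem shows that the law of $(h|_{O_i})_{i\le n}$ has the same null sets as a product measure.

Let $\chi_1,\dots,\chi_n$ be continuous on $[-\infty,\infty]$. The bounded variable $g_i=\E[\chi_i(Z_{R_i}-m)\,|\,h]$ is a function of $h|_{O_i}$, and it converges weak-$*$ in $L^\infty$ to $\bar g_i=\E[\chi_i(\zeta_{R_i})\,|\,h]$. Since the marks are independent, $\prod g_i$ converges in the same sense to $\E[\prod\chi_i(\zeta_{R_i})\,|\,h]$. Now weak-$*$ convergence in $L^\infty$ depends only on the null sets. Under a product measure, testing against product functions shows that $\prod g_i\to\prod\bar g_i$. The two limits coincide, so the $\zeta_{R_i}$ are conditionally independent.

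For $S\in\D_k$ and $l\ge k+2$, let $R(S)$ be the union of the squares of $\D_l$ contained in the interior of $S$. The variables $\zeta_{R(S)}$ are conditionally independent. By Lemmas \ref{lem:adm} and \ref{lem:unique}, for every $x\in\R$,
\[
\P(\zeta_{R(S)}\le x<\zeta_S\,|\,h)\le\alpha'e^{-2x}\mu(S\setminus R(S)).
\]
This tends to zero as $l\to\infty$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:front}]
Let $\alpha'$ be the constant of Lemma \ref{lem:unique} for the family $(\mathcal N_v)$. Fix $x\in\R$ and $R\in\D$, and let $\pi_S=\P(\zeta_S>x\,|\,h)$. Let $S$ range over the squares of $\D_k$ contained in $R$, and let $k\to\infty$. Since $\pi_S\le\alpha'e^{-2x}\mu(S)$ and $\mu$ has no atoms, $\max_S\pi_S\to0$. By \eqref{Nlimit}, $\sum_S\pi_S\to\alpha'e^{-2x}\mu(R)$. Lemma \ref{lem:indep} now gives
\[
\P(\zeta_R\le x\,|\,h)=\lim_{k\to\infty}\prod_S(1-\pi_S)=\exp(-\alpha'e^{-2x}\mu(R)).
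\]
Since $\bar u(0)=u_*$, we must have $\alpha'=\alpha_0$. Together with Lemma \ref{lem:indep}, this identifies the limit law, which is thus the same for all subsequences. In particular $\bar u$, and hence the function $\bar A$ in \eqref{Abar}, do not depend on the subsequence.
\end{proof}

\section{The layer near zero}\label{sec:origin}

By Lemma \ref{lem:reg}, every sequence $(Q,p)\to(2,0)$ has a subsequence along which
\begin{equation}\label{hatlimit}
u/u(0)\to\hat u\ \text{ locally uniformly},\qquad p/u(0)\to\hat p\in[0,2].
\end{equation}
Let $\hat U=e^{2x}\hat u$. Lemmas \ref{lem:slow} and \ref{lem:AB} give $A(x)/u(0)\to0$ for each $x$. So by \eqref{maineq}, $B/u(0)$ converges pointwise to $\hat B=\varphi*\hat U-\hat U$, and $|\hat B(x)|\le Ce^{-|x|}$. Put
\[
a=\int\hat B(y)\,dy,\qquad b=\int y\hat B(y)\,dy.
\]
By part 3 of Lemma \ref{lem:reg}, we may apply Lemma \ref{lem:linear} to $x\mapsto\hat U(-x)$. This gives
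\begin{equation}\label{hatU}
\hat U(x)=\frac2{\sigma^2}(b-ax)+O(e^{cx})\quad\text{as }x\to-\infty,\qquad
\hat U(x)=\frac{2a}{\sigma^2}(-x)^++O(1)\quad\text{on }\R.
\end{equation}
In particular $a\ge0$. The numbers $a$, $b$, and $\hat p$ depend on the subsequence, but they always satisfy the same linear relation.

\begin{proposition}\label{prop:origin}
There are constants $\ell_0\in\R$ and $\kappa_1>0$ such that every limit in \eqref{hatlimit} satisfies $b=\ell_0a+\kappa_1\hat p$ and $(a,\hat p)\ne(0,0)$.
\end{proposition}

This will follow from the next lemma.

\begin{lemma}\label{lem:rep}
There are functions $\Pi_k$ and $I_k$, not depending on the subsequence, such that for every $x\in\R$,
\[
\hat u(x)=\lim_{k\to\infty}\big(\hat p\,\Pi_k(x)+aI_k(x)\big).
\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $x$. We call a quantity \emph{negligible} if its ratio to $u(0)$ tends to zero when we first take the upper limit of its absolute value along the subsequence and then let $k\to\infty$. By \eqref{Pk} and \eqref{hatU}, for fixed $y$ and $k\ge1$,
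\begin{equation}\label{sqrtk}
\lim\PP^ku(y)/u(0)=e^{-2y}\,\E\hat U(y+\eta_k)\le C_y\sqrt k .
\end{equation}
Let $\Lambda_n^S(x)$ be the event that $X_{S_j}>x$ for all $j\le n$. Put $r=\lceil k^{1/10}\rceil$ and $n=k-r$, and define
\begin{gather*}
\Pi_k^Q(x)=\sum_{j<k}\sum_{S\in\D_j}\P(\Lambda_j^S(x)),\qquad
\Sigma_k(x)=\sum_{S\in\D_k}\P(\Lambda_n^S(x),\,Z_S>x),\\
\Sigma_k^\circ(x)=\sum_{S\in\D_k}\E[u(x-V_S);\,\Lambda_n^S(x)].
\end{gather*}

\emph{Step 1: inclusion and exclusion.} The event $\{Z_\Sq>x\}$ is the union of the events $\{S\text{ is marked}\}\cap\Lambda_j^S(x)$ for $S\in\D_j$ and $j<k$, and the events $\Lambda_{k-1}^S(x)\cap\{Z_S>x\}$ for $S\in\D_k$. Fix $k$. An intersection of two of these events that involves one of the first kind has probability at most $p^2+p\PP^ku(x)=o(u(0))$. If two events of the second kind occur, let $R$ be the last common ancestor of the two squares. Then two children of $R$ have $Z$-value above $x$, which has probability at most $\E F(x-V_R)$. This is $o(u(0))$ by dominated convergence, since $F/u(0)\to0$ pointwise and $F\le\PP u$. Hence
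\begin{equation}\label{step1}
u(x)=p\,\Pi_k^Q(x)+\sum_{S\in\D_k}\P(\Lambda_{k-1}^S(x),\,Z_S>x)+o(u(0)).
\end{equation}

\emph{Step 2: removing the last constraints.} On $\Lambda_n^S(x)\setminus\Lambda_{k-1}^S(x)$, one of the following occurs:
\begin{enumerate}
\item[(i)] $|\Delta_{S_j}|>r$ or $|V_{S_{j+1}}-V_{S_j}|>r$ for some $j<k$;
\item[(ii)] $V_{S_j}>x-r$ for all $j\le n$, and $V_S\le x+r^2$.
\end{enumerate}
We intersect with $\{Z_S>x\}$ and sum over $S\in\D_k$. By \eqref{CM} and Lemma \ref{lem:field}, case (i) contributes at most $Cke^{-r}\PP^ku(x-C)$, which is negligible by \eqref{sqrtk}. By \eqref{tilt}, the contribution of case (ii), divided by $u(0)$, converges to
\[
e^{-2x}\,\E\big[\hat U(x-\eta_k);\ \min_{j\le n}\eta_j>x-r,\ \eta_k\le x+r^2\big].
\]
This is at most $Cr^3/\sqrt n$ by \eqref{hatU} and (T4). In view of \eqref{step1}, the difference $u(x)-p\,\Pi_k^Q(x)-\Sigma_k(x)$ is therefore negligible.

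\emph{Step 3: decoupling.} Fix $\theta\in(0,1)$. Let $\chi$ be the continuous function that is $0$ on $(-\infty,x]$, is $1$ on $[x+\theta,\infty)$, and is linear in between. For $S\in\D_k$, put $f_S=\chi(\min_{j\le n}X_{S_j})$ and $g_S=\chi(Z_S)$.

Condition on $V_S$ and on the marks. Then $f_S$ is a function of $(X_{S_j})_{j\le n}$, and $g_S$ is a function of $(X_{S'}-V_S)_{S'\subseteq S}$. The second family is independent of $V_S$, so the conditioning does not change the covariances between the two families. By Lemma \ref{lem:field}, these are at most $2^{3-r}$ in absolute value. Both functions are $1/\theta$-Lipschitz for the supremum norm, and $g_S$ vanishes on $\{Z_S\le x\}$. We apply (T3) after ignoring the marks beyond a finite level and mollifying, and then remove these approximations. Averaging over $V_S$ and the marks gives
\[
\big|\E[f_Sg_S]-\E\big[f_S\,\E[g_S\,|\,V_S]\big]\big|\le2^{3-r}\theta^{-2}\,\P(Z_S>x-1).
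\]
The sum of these errors over $S$ is negligible by \eqref{sqrtk}. Now $\sum_S\E[f_Sg_S]$ lies between $\Sigma_k(x+\theta)$ and $\Sigma_k(x)$, while $\sum_S\E[f_S\E[g_S|V_S]]$ lies between $\Sigma_k^\circ(x+\theta)$ and $\Sigma_k^\circ(x)$. We use this at $x$ and at $x-\theta$, along with Step 2 and the monotonicity of $\Pi_k^Q$. Up to negligible terms, we obtain
\begin{equation}\label{sandwich}
u(x+\theta)\le p\,\Pi_k^Q(x)+\Sigma_k^\circ(x)\le u(x-\theta).
\end{equation}

\emph{Step 4: passing to the limit.} Along the subsequence, $\Pi_k^Q(x)$ converges to its value $\Pi_k(x)$ at $Q=2$. Likewise $\Sigma_k^\circ(x)/u(0)$ converges to $\sum_S\E[\hat u(x-V_S);\Lambda_n^S(x)]$, evaluated at $Q=2$. By \eqref{hatU}, this sum is
\[
aI_k(x)+O\Big(\sum_{S\in\D_k}\E[e^{2V_S};\,\Lambda_n^S(x)]\Big),
\]
where
\[
I_k(x)=\frac2{\sigma^2}\sum_{S\in\D_k}\E\big[(V_S-x)^+e^{2(V_S-x)};\,\Lambda_n^S(x)\big].
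\]
Under the probability measure $4^ke^{2V_S}d\P$, the sequence $(V_{S_j})$ has the law of $(\eta_j)$. The $\Delta_{S_j}$ are then Gaussian with bounded mean and variance, by Lemma \ref{lem:field}. On $\Lambda_n^S(x)$, either some $\Delta_{S_j}$ exceeds $r$ or $\min_{j\le n}V_{S_j}>x-r$. The error term is thus $O(ke^{-r}+r/\sqrt n)$, which tends to zero. By \eqref{sandwich}, all limit points of $\hat p\,\Pi_k(x)+aI_k(x)$ lie between $\hat u(x+\theta)$ and $\hat u(x-\theta)$. Since $\hat u$ is continuous and $\theta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:origin}]
Since $\hat u(0)=1$, Lemma \ref{lem:rep} shows that $(a,\hat p)\ne(0,0)$. It also shows that any linear relation among the pairs $(a,\hat p)$ of finitely many limits holds among the corresponding functions $\hat u$, and therefore among the numbers $b$. Hence $b=\ell_0a+\kappa_1\hat p$ for some real constants $\ell_0$ and $\kappa_1$.

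To see that $\kappa_1>0$, take a limit along which $Q=2$ and $p\to0$. Integrating \eqref{maineq} gives $\int B=-\int A\le0$. So $a\le0$, which forces $a=0$ and $\hat p>0$. By \eqref{slow}, $\hat U(x)\ge e^{\theta x}/C_\theta$ for all $x\le0$ and $\theta>0$. This is compatible with \eqref{hatU} only if $b>0$. Thus $\kappa_1=b/\hat p>0$.
\end{proof}

\section{Matching the layers: proof of Theorem \ref{thm:master}}\label{sec:match}

Let $\bar a=\int\bar A>0$ and $\ell_1=\bar a^{-1}\int y\bar A(y)\,dy$. Define
\[
t_0=\ell_0-\ell_1-m,\qquad\kappa_0=\frac{\kappa_1}{\bar a}\,e^{-2(\ell_0-\ell_1)},\qquad\alpha=\alpha_0e^{2(\ell_0-\ell_1)}.
\]
By Proposition \ref{prop:front}, it suffices to show that $\tau-t_0\to0$. We may pass to a subsequence along which \eqref{hatlimit} holds and $L-t_0$ has a limit in $[-\infty,\infty]$.

If $\phi''+\omega^2\phi=0$, then $e^{\omega^2\sigma^2/2}\varphi*\phi=\phi$. For $|\omega|<1/2$, the function $\phi$ grows at most like $e^{|x|/2}$, while $U$ decays at least like $e^{-|x|}$. We may therefore integrate \eqref{maineq} against $\phi$, which gives the exact identity
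\begin{equation}\label{identity}
\int\phi(x)A(x)\,dx=-\int\phi(x)B(x)\,dx .
\end{equation}

First take $\phi(x)=s(\ell_0-x)$. By Lemma \ref{lem:AB}, dominated convergence, and Proposition \ref{prop:origin}, the right side of \eqref{identity} is
\[
u(0)\big(b-\ell_0a+o(1)\big)=\kappa_1p+o(u(0)).
\]
By \eqref{addition}, $\phi(m+y)=s(t_0)s'(y-\ell_1)-s'(t_0)s(y-\ell_1)$. Write $w=1+|s(t_0)|$, so that $|s'(t_0)|\le w$. By Lemma \ref{lem:AB}, Proposition \ref{prop:front}, and the choice of $\ell_1$, the left side of \eqref{identity} is $e^{Qm}(\bar a\,s(t_0)+o(w))$.

Next take $\phi(x)=s'(\ell_0-x)$. The same estimates give $u(0)(a+o(1))=O(e^{Qm}w)$. Since $(a,\hat p)\ne(0,0)$, it follows that $u(0)=O(p+e^{Qm}w)$. The term $o(u(0))$ above can thus be absorbed into the other errors, and we arrive at
\begin{equation}\label{matching}
\kappa_0\,p\,e^{Qt_0}=s(t_0)+o\big(1+|s(t_0)|\big).
\end{equation}

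There are three cases. Suppose first that $L-t_0\to-\infty$. By Lemma \ref{lem:arch}, $t_0\le3L/2+O(1)$, so $s(t_0)\to-\infty$. This contradicts \eqref{matching}, and this case does not occur. If $L-t_0\to\infty$, then \eqref{matching} says that $\kappa_0p\sim\psi(t_0)$. If $L-t_0\to y_0\in\R$, then it says that $\kappa_0pe^{Qt_0}\to y_0$, and in particular $y_0\ge0$.

In the last two cases, Lemma \ref{lem:psi} shows that for each $\theta>0$ we eventually have
\[
1<t_0-\theta<L\qquad\text{and}\qquad\psi(t_0-\theta)>\kappa_0p>\psi(t_0+\theta).
\]
Since $\psi$ is decreasing on $[1,L)$ and $\tau<L$, this gives $|\tau-t_0|<\theta$. Hence $\tau-t_0\to0$, and Theorem \ref{thm:master} is proved.\qed

\end{document}
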